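\documentclass[10pt,twoside]{article}
\usepackage{amssymb,latexsym,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Gr}{\mathcal{G}}

\begin{document}
\title{On the Lane-Emden conjecture in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Lane-Emden system
\begin{eqnarray*}
\left\{\begin{array}{lcl}
-\Delta_G u&=&v^p\ \ \text{in}\ \ G,\\
-\Delta_G v&=&u^q\ \ \text{in}\ \ G,
\end{array}\right.
\end{eqnarray*}
on a Carnot group $G$ of homogeneous dimension $Q$. Scaling and the Pohozaev identity predict that no positive solution exists {\it under} the critical hyperbola, that is, when $\frac1{p+1}+\frac1{q+1}>\frac{Q-2}{Q}$. This is the Lane-Emden conjecture if $G=\R^N$, and it is a theorem of Ma and Ou for the scalar equation on the Heisenberg groups. We show that the prediction is false in general. There are explicit groups of step three, and a fixed $\delta>0$, for which bounded positive solutions exist whenever $p,q\ge1$ and
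$$1-\frac2Q\le \frac1{p+1}+\frac1{q+1}\le 1-\frac{2}{(1+\delta)Q}.$$
In particular, the Gidas-Spruck theorem does not extend to Carnot groups: the single equation $-\Delta_Gu=u^p$ can have bounded positive solutions with $1<p<\frac{Q+2}{Q-2}$. The same happens for $\Delta_G^2u=u^p$ with $1<p<\frac{Q+4}{Q-4}$, and there are examples of every step larger than two.
\end{abstract}

\section{Introduction and main results}

This paper is concerned with the system
\begin{eqnarray}\label{main}
\left\{\begin{array}{lcl}
-\Delta_G u&=&v^p\ \ \text{in}\ \ G,\\
-\Delta_G v&=&u^q\ \ \text{in}\ \ G,
\end{array}\right.
\end{eqnarray}
where $pq>1$ and $G$ is a Carnot group. Thus $G$ is a simply connected Lie group whose algebra is $V_1\oplus\dots\oplus V_r$, with $[V_1,V_i]=V_{i+1}$ and $V_{r+1}=0$. The integer $r$ is the step, $Q=\sum_i i\dim V_i$ is the homogeneous dimension, and $\Delta_G$ is the sum of the squares of a basis of left-invariant fields in $V_1$. We assume $Q\ge3$.

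Groups of step one are the spaces $\R^N$. There, Gidas and Spruck \cite{gs} proved that $-\Delta u=u^p$ has no positive solution for $1<p<\frac{N+2}{N-2}$. For the system, the Lane-Emden conjecture places the threshold at the critical Sobolev hyperbola. It was proved for radial solutions by Mitidieri \cite{m}, for $N=3$ by Serrin-Zou \cite{sz} and Pol\'a\v cik-Quittner-Souplet \cite{pqs}, and for $N=4$ by Souplet \cite{so}. Fazly and Ghoussoub \cite{fg} studied its extension to H\'enon weights, and verified it for bounded solutions when $N=3$. A recent preprint settles both conjectures.

\medskip
\noindent{\bf Theorem A. (OpenAI \cite{oai})}\quad{\it Let $N\ge2$, $p,q>0$ and $a,b\in\R$. If $\frac{N+a}{p+1}+\frac{N+b}{q+1}>N-2$, then the system $-\Delta u=|x|^av^p$, $-\Delta v=|x|^bu^q$ has no positive solution in $\R^N$.}
\medskip

The solutions on the hyperbola have since been classified, for $a=b=0$, by Guo, Hu, Peng and Yuan \cite{ghpy}.

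The structure that singles out the hyperbola is present on every Carnot group. There are translations, dilations and a maximum principle. There is a Sobolev inequality with exponent $\frac{2Q}{Q-2}$ \cite{fo}, and there are Pohozaev identities \cite{gl,gv}. The natural form of the {\it Lane-Emden conjecture} in this setting is therefore the following.

\begin{conj}\label{conj}
System (\ref{main}) has no positive solution when $(p,q)$ is under the critical hyperbola of $G$, that is, when
\begin{equation}\label{curve}
\frac1{p+1}+\frac1{q+1}>\frac{Q-2}{Q}.
\end{equation}
In particular, the equation
\begin{equation}\label{single}
-\Delta_Gu=u^p\ \ \text{in}\ \ G
\end{equation}
has no positive solution for $1<p<\frac{Q+2}{Q-2}$.
\end{conj}

Outside the Euclidean case, even the scalar statement has proved difficult. The following range was first obtained on the Heisenberg groups by Birindelli, Capuzzo Dolcetta and Cutr\`\i\ \cite{bcc}.

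\medskip
\noindent{\bf Theorem B. (Capuzzo Dolcetta-Cutr\`\i\ \cite{cc})}\quad{\it On any Carnot group, (\ref{single}) has no positive solution if $1<p\le\frac{Q}{Q-2}$.}
\medskip

On the Heisenberg groups, Birindelli and Prajapat \cite{bp} reached the Sobolev exponent for cylindrical solutions, and Xu \cite{xu} enlarged the range of Theorem B without symmetry. The full range was finally obtained by extending an identity of Jerison and Lee \cite{jl}.

\medskip
\noindent{\bf Theorem C. (Ma-Ou \cite{mo})}\quad{\it If $G$ is a Heisenberg group, then (\ref{single}) has no positive solution for $1<p<\frac{Q+2}{Q-2}$.}

\subsection{Positive solutions under the critical hyperbola}

We shall show that Conjecture \ref{conj} is false. For integers $n,\ell\ge1$, let $G_{n,\ell}$ be the set of points $(x,w,z,y)$, where $x\in\R^n$ and $(w_j,z_j,y_j)\in\R\times\R^n\times\R$ for $1\le j\le\ell$, with the product
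\begin{equation}\label{law}
(x,w,z,y)\circ(x',w',z',y')=\big(x+x',\ w_j+w_j',\ z_j+z_j'+w_j'x,\ y_j+y_j'+2x\cdot z_j'+|x|^2w_j'\big).
\end{equation}
The fields $X_i=\partial_{x_i}$ and $W_j=\partial_{w_j}+x\cdot\nabla_{z_j}+|x|^2\partial_{y_j}$ are left-invariant. Their only nonzero iterated brackets, up to sign, are $[X_i,W_j]=\partial_{z_{ji}}+2x_i\partial_{y_j}$ and $[X_i,[X_i,W_j]]=2\partial_{y_j}$. So $G_{n,\ell}$ is a Carnot group of step three, with
$$\Delta_G=\Delta_x+\sum_{j=1}^{\ell}\left(\partial_{w_j}+x\cdot\nabla_{z_j}+|x|^2\partial_{y_j}\right)^2,\qquad Q=n+(2n+4)\ell .$$

\begin{thm}\label{result}
There are integers $n$ and $\ell_0$ with the following property. Let $\delta=\frac1{2n+4}$, $\ell\ge\ell_0$ and $G=G_{n,\ell}$. For all $p,q\ge1$ such that
\begin{equation}\label{band}
\frac1{p+1}+\frac1{q+1}=\frac{Q'-2}{Q'}\quad\text{with}\quad Q\le Q'\le(1+\delta)Q,
\end{equation}
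system (\ref{main}) has a smooth, bounded, positive solution. It satisfies $\int_Gu^{q+1}=\infty$, and $u=v$ if $p=q$.
\end{thm}

Condition (\ref{curve}) means $Q'>Q$. The conjecture therefore fails in a band that runs along the whole part $p,q\ge1$ of the hyperbola. Taking $p=q$, and then $q=1$, gives the two scalar cases.

\begin{cor}\label{scalar}
Let $G$ be as in Theorem \ref{result} and $Q_*=(1+\delta)Q$. Then (\ref{single}) has a bounded positive solution whenever
$$\frac{Q_*+2}{Q_*-2}\le p\le\frac{Q+2}{Q-2},$$
and $\Delta_G^2u=u^p$ has a bounded positive solution whenever $\frac{Q_*+4}{Q_*-4}\le p\le\frac{Q+4}{Q-4}$.
\end{cor}

Since $\delta$ does not depend on $\ell$, the first interval covers a fixed proportion of the gap between Theorems B and C as $Q\to\infty$. At its right endpoint we obtain bounded positive solutions of the critical equation with infinite energy, which do not exist in $\R^N$ \cite{cgs}. The local bounds that accompany the Euclidean Liouville theorem \cite{pqs} are lost as well.

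\begin{cor}\label{steps}
For every $r\ge3$ there are a Carnot group of step $r$ and an exponent $1<p<\frac{Q+2}{Q-2}$ for which (\ref{single}) has a bounded positive solution. On this group, there are positive solutions of $-\Delta_Gu=u^p$ in the unit ball with arbitrarily large values at the center.
\end{cor}

To our knowledge, these are the first positive solutions of (\ref{single}) with a subcritical exponent on a Carnot group. The closest counterexample we know is that of Bian and Yang \cite{by}, who found subcritical entire solutions of a competitive Schr\"odinger system in $\R^N$, $N\ge5$. That system has no comparison principle, whereas (\ref{main}) is cooperative and (\ref{single}) is a single equation.

\subsection{The role of a subgroup that is not dilation invariant}

Our solutions depend only on $x$, $z$ and $y-\frac n2w$. They are invariant under a subgroup that the dilations do not preserve, and on the quotient the Pohozaev identity is no longer an obstruction.

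Here is an informal description of what happens on the quotient. When $\ell$ is much larger than $n$, the distribution of $x$ is the ground state of a Schr\"odinger operator in $\R^n$. When $n$ is large, this ground state lives on a thin spherical shell. At the scale where the shell meets the sphere $|x|^2=n/2$, the variables $y_j-\frac n2w_j$ hardly diffuse, and functions of a given energy occupy an abnormally small volume. Just beyond that scale, the volume grows faster than it does on $G$ itself. This produces a local extremum of the Sobolev quotient, even for subcritical exponents.

The proof combines the dual variational method for Hamiltonian systems \cite{cv} with a penalization in the spirit of del Pino-Felmer \cite{df} and Byeon-Wang \cite{bw}. The penalization is removed by an estimate of Brezis-Kato type \cite{bk}. The idea of looking at semidirect products was suggested by the example of Regev and Shinkar \cite{rs}, in which a heat kernel ratio on a lamplighter group fails to be monotone.

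\section{Integral estimates on the quotient}

Set $k=n+1$ and
$$P(x)=\left(x,\ |x|^2-\frac n2\right)\in\R^k,\qquad M_\ell=\R^n\times\R^{k\times\ell}.$$
A point of $M_\ell$ is written $(x,\Xi)$, and $\xi_1,\dots,\xi_\ell$ are the columns of the matrix $\Xi$. Define $\pi:G\to M_\ell$ by keeping $x$ and setting $\xi_j=(z_j,\,y_j-\frac n2w_j)$. Then $(w,\pi)$ is a system of linear coordinates on $G$ that preserves Lebesgue measure, and $W_j(\phi\circ\pi)=(P\cdot\nabla_{\xi_j}\phi)\circ\pi$. Hence
$$\Delta_G(\phi\circ\pi)=(L\phi)\circ\pi,\qquad L:=\Delta_x+\sum_{j=1}^\ell\big(P(x)\cdot\nabla_{\xi_j}\big)^2 .$$
We write $|\nabla_L\phi|^2=|\nabla_x\phi|^2+\sum_j(P\cdot\nabla_{\xi_j}\phi)^2$.

\begin{lemma}\label{sobolev}(Sobolev inequality).
Let $\ell\ge1$ and $D=D_\ell:=Q-\ell$. For $\phi\in C_c^\infty(M_\ell)$,
$$\|\phi\|_{\frac{2D}{D-2}}\le C(n,\ell)\,\|\nabla_L\phi\|_2 .$$
\end{lemma}

\noindent{\bf Proof:} The Folland-Stein inequality \cite{fo} states that $\|F\|_{2Q/(Q-2)}\le C\|\nabla_GF\|_2$ on $G$. Apply it to $F=(\phi\circ\pi)\chi(w/t)$, with a fixed nonzero $\chi\in C_c^\infty(\R^\ell)$ and $t>0$. This gives
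$$\|\phi\|^2_{\frac{2Q}{Q-2}}\le Ct^{2\ell/Q}\left(\|\nabla_L\phi\|_2^2+t^{-2}\|\phi\|_2^2\right).$$
With $t=\|\phi\|_2/\|\nabla_L\phi\|_2$ we get $\|\phi\|_{2Q/(Q-2)}\le C\|\nabla_L\phi\|_2^{D/Q}\|\phi\|_2^{1-D/Q}$. This is a Gagliardo-Nirenberg inequality of dimension $D$. By the truncation theorem of \cite{bcls}, it is equivalent to the Sobolev inequality of the same dimension. \hfill$\Box$

\medskip
From now on $\ell>k+1$, and
$$\nu=\ell-k-1,\qquad S=\frac4{\nu^2}\,\Xi\,\Xi^T .$$
For almost every $\Xi$, the matrix $S$ is positive definite. A function is called {\it invariant} if it is unchanged by $\Xi\mapsto\Xi O$ for all $O\in O(\ell)$, that is, if it depends only on $(x,S)$. The operator $L$ commutes with this action.

We use Wishart's formula \cite[Theorem 2.1.14]{mu}: for $j\ge k$, the image of Lebesgue measure on $\R^{k\times j}$ under $\Xi\mapsto\Xi\Xi^T$ is a constant multiple of $(\det Z)^{(j-k-1)/2}dZ$ on the positive definite matrices $Z$. Accordingly, let $m$ be the constant multiple of Lebesgue measure on $M_\ell$ for which
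\begin{equation}\label{measure}
\int\phi\,dm=\iint\phi(x,S)\,(\det S)^{\nu/2}\,dx\,dS\quad\text{for invariant }\phi .
\end{equation}
Integrals and norms on $M_\ell$ are henceforth taken with respect to $m$, and $\E(\phi)=\int|\nabla_L\phi|^2dm$. Finally, set
$$\Lambda(S)=\inf\left\{\int_{\R^n}|\nabla\psi|^2+P^TS^{-1}P\,\psi^2\ ;\ \psi\in C_c^\infty(\R^n),\ \int_{\R^n}\psi^2=1\right\}.$$

\begin{lemma}\label{hardy}(Hardy inequality).
For $\phi\in C_c^\infty(M_\ell)$, we have $\int\Lambda(S)\phi^2\,dm\le\E(\phi)$.
\end{lemma}

\noindent{\bf Proof:} Fix $x$. Since $P(x)\ne0$, there is an invertible matrix $T$ with $Te_1=P(x)$. Write $\Xi=T\tilde\Xi$. Then $(P\cdot\nabla_{\xi_j}\phi)_{j}$ is the gradient of $\phi$ with respect to the first row of $\tilde\Xi$. Moreover
$$P^T(\Xi\Xi^T)^{-1}P=\big((\tilde\Xi\tilde\Xi^T)^{-1}\big)_{11}=\rho^{-2},$$
where $\rho$ is the distance in $\R^\ell$ from that row to the span of the other $k-1$ rows. For almost every choice of those rows, the span has codimension $\nu+2$. The classical Hardy inequality in $\R^{\nu+2}$ has constant $\nu^2/4$, so
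$$\int\sum_j(P\cdot\nabla_{\xi_j}\phi)^2\,d\Xi\ge\int P^TS^{-1}P\,\phi^2\,d\Xi .$$
Add $\int|\nabla_x\phi|^2d\Xi$, integrate in $x$, and use the definition of $\Lambda$ for each fixed $\Xi$. \hfill$\Box$

\medskip
The next estimate involves an exponent that does not depend on $\ell$.

\begin{lemma}\label{small}(Small sets).
Let $\mathcal B$ be a measurable set of pairs $(x,S)$, and let $|\mathcal B|$ be its measure for $dx\,dS$. With $D_0:=D_{k+1}$, we have for $\phi\in C_c^\infty(M_\ell)$,
$$\int_{\{(x,S)\in\mathcal B\}}\phi^2\,dm\le C(n)\,\ell\,|\mathcal B|^{2/D_0}\,\E(\phi).$$
\end{lemma}

\noindent{\bf Proof:} Write $\Xi=(\Xi',\Xi'')$, where $\Xi'$ consists of the first $k+1$ columns, so that $\Xi\Xi^T=\Xi'\Xi'^T+\Xi''\Xi''^T$. For $j=k+1$ the density in Wishart's formula is constant. Hence, for fixed $\Xi''$, the set of $(x,\Xi')\in M_{k+1}$ such that $(x,S)\in\mathcal B$ has Lebesgue measure at most $C(n)\nu^{k(k+1)}|\mathcal B|$. Apply H\"older's inequality and Lemma \ref{sobolev} on $M_{k+1}$, note that $2k(k+1)\le D_0$, and integrate in $\Xi''$. \hfill$\Box$

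\medskip
Let $\Omega_R=\{|x|<R,\ |\Xi|<R\}$, and let $H_R$ be the completion of $C_c^\infty(\Omega_R)$ for $\E$. The three lemmas extend to $H_R$ by density. Denote by $\Gr$ the inverse of $-L$ on $H_R$. It is symmetric, and it preserves positivity and invariance. Since $L$ satisfies H\"ormander's condition, $H_R$ is compactly embedded in $L^2(\Omega_R)$.

\begin{lemma}\label{green}(The Green operator).
\begin{enumerate}
\item[(i)] If $1<t<D/2<t'$ and $\frac1{t^*}=\frac1t-\frac2D$, then $\|\Gr f\|_{t^*}\le C\|f\|_t$ and $\|\Gr f\|_\infty\le C(\|f\|_t+\|f\|_{t'})$, with $C$ independent of $R$.
\item[(ii)] If $p,q\ge1$ satisfy (\ref{band}), then $\Gr$ is compact from $L^{(p+1)/p}(\Omega_R)$ to $L^{q+1}(\Omega_R)$.
\item[(iii)] If $1<r<2$, $0\le f\in L^{(p+1)/p}(\Omega_R)$ and $u=\Gr f$, then $u^{r/2}\in H_R$ and
$$\E(u^{r/2})\le c_r\int fu^{r-1},\qquad c_r:=\frac{r^2}{4(r-1)} .$$
\end{enumerate}
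\end{lemma}

\noindent{\bf Proof:} By Lemma \ref{sobolev}, the Dirichlet semigroup satisfies $\|e^{\tau L}\|_{1\to\infty}\le C\tau^{-D/2}$, uniformly in $R$. The bounds in (i) are the standard consequences of this estimate \cite[Chapter II]{vsc}. Assertion (ii) follows by interpolating (i) with the compactness on $L^2$, because $\frac p{p+1}-\frac1{q+1}=\frac2{Q'}<\frac2D$. For (iii) with bounded $f$, test the equation with $(u+\eta)^{r-1}-\eta^{r-1}\le u^{r-1}$ and let $\eta\to0$. In general, replace $f$ by $\min(f,j)$ and let $j\to\infty$. \hfill$\Box$

\section{On the gap between two scales}

In this section and the next, $C$ denotes absolute constants, unless stated otherwise. We first take $n$ sufficiently large, and then $\ell$ sufficiently large depending on $n$. The symbol $o(1)$ refers to $\ell\to\infty$ with $n$ fixed, and is uniform in $p$, $q$ and $R$.

The Gaussian $\psi^2=\pi^{-n/2}e^{-|x|^2}$ gives $|x|^2$ mean $n/2$ and variance $n/2$. Therefore
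\begin{equation}\label{resonance}
\int_{\R^n}|\nabla\psi|^2+P^TS_1^{-1}P\,\psi^2=n+\frac12\qquad\text{for}\quad S_1={\rm diag}(1,\dots,1,n).
\end{equation}
So at this scale $\det S^{-1}$ can be as large as $n^{-1}$. The next lemma says that at larger scales it is smaller by a power of $n$, once the natural homogeneity is taken out.

\begin{lemma}\label{osc}
If $\Lambda(S)\le n/2$, then $\det S^{-1}\le Cn^{-7/6}\left(\Lambda(S)/n\right)^{2n+3}$.
\end{lemma}

\noindent{\bf Proof:} Completing the square, we have
$$V:=P^TS^{-1}P=x^TBx+\beta Y^2,\qquad Y=|x|^2-2c\cdot x-b,$$
where $B$ is positive definite, $\beta>0$, $c\in\R^n$, $b=n/2$ and $\det S^{-1}=\beta\det B$. Let $\tau=\Lambda(S)/n\le\frac12$. Replace $x$ by $x/\sqrt\tau$ and divide the operator $-\Delta+V$ by $\tau$. This changes $(B,\beta,b)$ into $(B/\tau^2,\beta/\tau^3,\tau b)$. It is thus enough to prove that
\begin{equation}\label{goal}
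\beta\det B\le Cn^{-7/6}\quad\text{when the ground state energy is $n$ and } b\le n/4 .
\end{equation}
After a rotation, $B={\rm diag}(B_i)$. Comparison with the harmonic oscillator gives
\begin{equation}\label{trace}
\sum_i\sqrt{B_i}\le n .
\end{equation}

For $\|\psi\|_2=1$, the logarithmic Sobolev inequality \cite{gr} and Jensen's inequality read
$$\int|\nabla\psi|^2\ge\int\psi^2\log\psi^2+n+\frac n2\log\pi,\qquad \int\psi^2(\log\psi^2+V)\ge-\log\int e^{-V}.$$
Since the ground state energy is $n$, they imply $\pi^{-n/2}\int e^{-V}\ge1$. In other words,
$$\sqrt{\beta\det B}\le Z:=\sqrt\beta\;\mathbb E\,e^{-\beta Y^2},$$
where $\mathbb E$ is the mean for the probability density proportional to $e^{-x^TBx}$. We shall show that $Z\le Cn^{-7/12}$, which is (\ref{goal}).

Let $0\le\vartheta\le1$ and $\zeta=\vartheta+it$. From $\sqrt\beta e^{-\beta Y^2}=\frac1{2\sqrt\pi}\int_\R e^{\zeta^2/4\beta}e^{-\zeta Y}dt$ we get
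\begin{equation}\label{fourier}
Z\le e^{\vartheta^2/4\beta}\int_\R\big|\mathbb E\,e^{-\zeta Y}\big|\,dt .
\end{equation}
A Gaussian integration gives
$$\mathbb E\,e^{-\zeta Y}=e^{\zeta b}\prod_i\Big(1+\frac\zeta{B_i}\Big)^{-1/2}\exp\Big(\frac{\zeta^2c_i^2}{B_i+\zeta}\Big),$$
and hence
\begin{equation}\label{modulus}
\frac{|\mathbb E\,e^{-\zeta Y}|}{\mathbb E\,e^{-\vartheta Y}}=\prod_i\Big(1+\frac{t^2}{(B_i+\vartheta)^2}\Big)^{-1/4}\exp\Big(-\frac{c_i^2B_i^2t^2}{(B_i+\vartheta)\big((B_i+\vartheta)^2+t^2\big)}\Big).
\end{equation}
By (\ref{trace}), at least half of the $B_i$ are at most $4$. So the product of the algebraic factors in (\ref{modulus}), even with one of them omitted, is at most $\varrho(t):=(1+t^2/25)^{-n/9}$. Set $\eta=n^{-2/3}$ and $\sigma=\sum_ic_i^2/B_i$. There are four cases.

\begin{enumerate}
\item[(a)] $\beta\le\eta^2$. Then $Z\le\sqrt\beta\le n^{-2/3}$.

\item[(b)] Some $B_i\le\eta$. With $\vartheta=0$, its factor is at most $(\eta/|t|)^{1/2}$. Thus
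$$Z\le\eta^{1/2}\int_\R|t|^{-1/2}\varrho(t)\,dt\le C\eta^{1/2}n^{-1/4}=Cn^{-7/12}.$$

\item[(c)] All $B_i\ge\eta$ and $\sigma\ge n^{3/2}$. With $\vartheta=0$, the product of the exponentials in (\ref{modulus}) is at most $\exp(-\frac\sigma2\min(t^2,\eta^2))$. Thus $Z\le C\sigma^{-1/2}+Ce^{-\sigma\eta^2/2}\le Cn^{-3/4}$.

\item[(d)] $\beta\ge\eta^2$ and $\sigma\le n^{3/2}$. Take $\vartheta=\eta$. By (\ref{trace}) and convexity,
$$\sum_i\log\Big(1+\frac\eta{B_i}\Big)\ge\sum_i\frac{\eta}{(\sqrt{B_i}+\sqrt\eta)^2}\ge\frac{\eta n}{(1+\sqrt\eta)^2}\ge\frac23\eta n .$$
Since $b\le n/4$, we find $\log\mathbb E\,e^{-\eta Y}\le\frac14\eta n-\frac13\eta n+\eta^2\sigma\le-\frac1{12}n^{1/3}+n^{1/6}$. By (\ref{fourier}) and (\ref{modulus}), $Z\le C\exp(-\frac1{12}n^{1/3}+n^{1/6})$.
\end{enumerate}
In each case $Z\le Cn^{-7/12}$. \hfill$\Box$

\medskip
We now fix the remaining parameters. Let $p,q\ge1$ satisfy (\ref{band}), which can be written as $\frac{p-1}{p+1}+\frac{q-1}{q+1}=\frac4{Q'}$. Then $p-1$ and $q-1$ are $O(1/\ell)$, and $\epsilon:=\sqrt{pq}-1$ equals $4/Q'+O(\ell^{-2})$. In particular,
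\begin{equation}\label{eps}
\frac4{2n+5}-o(1)\le\nu\epsilon\le\frac2n .
\end{equation}
Set
$$s_1=\Big(2-\frac4n\Big)\Big(\frac qp\Big)^{1/4},\qquad s_2=\Big(2-\frac4n\Big)\Big(\frac pq\Big)^{1/4},\qquad K=n^{\nu/25}.$$
Both $s_i$ equal $2-\frac4n+o(1)$, and
\begin{equation}\label{conjugate}
\frac{1+\epsilon}{s_1}=\frac p{s_2},\qquad\frac{1+\epsilon}{s_2}=\frac q{s_1}.
\end{equation}
The following two lemmas express the gap between the scales. What matters is that $0.51<0.54$.

\begin{lemma}\label{test}
For all large $R$ there are invariant functions $f,g\ge0$ on $\Omega_R$ such that
$$\int f^{\frac{p+1}p}=\int g^{\frac{q+1}q}=1,\qquad\int f^{s_2/p}\le\frac K\ell,\qquad\int g^{s_1/q}\le\frac K\ell,\qquad\int g\,\Gr f\ge n^{-1-0.51/n}.$$
\end{lemma}

\noindent{\bf Proof:} By (\ref{resonance}), there are non-negative, smooth, compactly supported functions $\psi(x)$ and $\chi(S)$, independent of $\ell$, such that $\int\psi^2dx=\int\chi^2dS=1$, $\chi$ is supported in a neighborhood of $S_1$ where $1\le\det S\le2n$, and
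$$\iint\left(|\nabla\psi|^2+P^TS^{-1}P\,\psi^2\right)\chi^2\,dx\,dS\le n+1 .$$
Let $\phi=(\det S)^{-\nu/4}\psi\chi$, and take $R$ so large that $\phi\in H_R$. We have $\nabla_\Xi\log\det S=2(\Xi\Xi^T)^{-1}\Xi$, so
$$\sum_j\Big(\frac\nu4\,P\cdot\nabla_{\xi_j}\log\det S\Big)^2=P^TS^{-1}P .$$
Also $|\nabla_\Xi\chi|=O(1/\nu)$. By (\ref{measure}), $\int\phi^2=1$ and $\E(\phi)\le n+1+o(1)$. The Cauchy-Schwarz inequality for $\E$ then gives $\int\phi\,\Gr\phi\ge1/\E(\phi)$.

Next, $\int\phi^t=\iint(\det S)^{\nu(2-t)/4}\psi^t\chi^t\,dx\,dS$ for $1<t\le2$. Hence
$$1-o(1)\le\|\phi\|_{\frac{p+1}p}\le(1+o(1))\,(2n)^{\frac\nu4\frac{p-1}{p+1}},$$
and likewise for $q$. The product of the two norms is at most $(1+o(1))(2n)^{\nu/Q'}$, and $\nu/Q'\le\frac1{2n}$. Let $f$ and $g$ be $\phi$ divided by these norms. Then
$$\int g\,\Gr f\ge\frac{1-o(1)}{(n+1)(2n)^{1/(2n)}}\ge n^{-1-0.51/n}.$$
Finally, $\int f^{s_2/p}$ and $\int g^{s_1/q}$ are at most $C(n)(2n)^{2\nu/n}\le K/\ell$. \hfill$\Box$

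\begin{lemma}\label{form}
Let $s\in\{s_1,s_2\}$, and let $\omega\ge0$ be an invariant function with $\omega^\epsilon\le\frac14$ and $\int\omega^s\le2K$. Then
$$\int\omega^\epsilon\phi^2\le n^{-1-0.54/n}\,\E(\phi)\qquad\text{for all }\phi\in H_R .$$
\end{lemma}

\noindent{\bf Proof:} Let $\mathcal B=\{(x,S);\ \omega^s(\det S)^{\nu/2}>2Ke^{\sqrt\ell}\}$. By (\ref{measure}), $|\mathcal B|\le e^{-\sqrt\ell}$. Since $\omega^\epsilon\le\frac14$, Lemma \ref{small} shows that $\mathcal B$ contributes $o(1)\E(\phi)$ to the integral.

Where $\Lambda(S)>n/2$, we have $\omega^\epsilon\le\Lambda(S)/(2n)$. At the remaining points, $(x,S)\notin\mathcal B$ and $\Lambda(S)\le n/2$, so that
$$\omega^\epsilon\le(1+o(1))\,K^{\epsilon/s}\,(\det S^{-1})^{\nu\epsilon/(2s)} .$$
By (\ref{eps}), $\frac{\nu\epsilon}{2s}\ge\frac1{2n+3}$ and $K^{\epsilon/s}\le n^{1/(25n)}e^{C/n}$. By Lemma \ref{osc}, $\det S^{-1}\le1$ at these points, and
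$$\omega^\epsilon\le(1+o(1))\,n^{\frac1{25n}}e^{C/n}\left(Cn^{-7/6}\right)^{\frac1{2n+3}}\frac{\Lambda(S)}n\le n^{-1-0.542/n}\Lambda(S).$$
In the last inequality we used $\frac7{12}-\frac1{25}>0.543$, with $n$ large. Thus $\omega^\epsilon\le n^{-1-0.542/n}\Lambda(S)$ everywhere outside $\mathcal B$, and Lemma \ref{hardy} finishes the proof. \hfill$\Box$

\section{On the existence of positive solutions}

We are now ready to construct the solutions, first on $\Omega_R$ and then on $G$.

\medskip
\noindent{\bf Proof of Theorem \ref{result}:} The argument has four steps. In the first three, $R$ is fixed and large enough for Lemma \ref{test}.

\medskip
\noindent{\bf Step 1}: A penalized maximization problem.

Choose a convex $C^1$ function $\Pi$ with $\Pi=0$ on $[0,1/\ell]$ and $\Pi'=1$ on $[2/\ell,\infty)$. Then
\begin{equation}\label{pi}
0\le\Pi'\le1,\qquad\Pi(t)\ge t-\frac2\ell,\qquad\Pi(t)\le t\,\Pi'(t)\le\Pi(t)+\frac2\ell .
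\end{equation}
Let $J$ be the supremum of $\int g\,\Gr f$ over the invariant functions on $\Omega_R$ that satisfy
\begin{equation}\label{constraints}
\int|f|^{\frac{p+1}p}+\Pi\Big(\frac1K\int|f|^{s_2/p}\Big)\le1,\qquad\int|g|^{\frac{q+1}q}+\Pi\Big(\frac1K\int|g|^{s_1/q}\Big)\le1 .
\end{equation}
Lemma \ref{test} gives
\begin{equation}\label{level}
J\ge n^{-1-0.51/n}.
\end{equation}
The constraints define bounded, closed, convex subsets of $L^{(p+1)/p}$ and $L^{(q+1)/q}$. By Lemma \ref{green}(ii), there is a maximizer $(f,g)$. We may take $f,g\ge0$, and equality holds in both constraints. Write $f=v_0^p$ and $g=u_0^q$. By (\ref{pi}),
\begin{equation}\label{apriori}
\int u_0^{s_1}\le2K,\qquad\int v_0^{s_2}\le2K .
\end{equation}

Since $1<s_2/p<(p+1)/p$, the first constraint is of class $C^1$. With $t=K^{-1}\int v_0^{s_2}$, the Lagrange multiplier rule gives
\begin{equation}\label{el}
\Gr g=\lambda\Big(v_0+\frac{s_2}{p+1}\,\frac{\Pi'(t)}K\,v_0^{s_2-p}\Big)\quad\text{a.e. in }\Omega_R ,
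\end{equation}
because both sides are invariant. Multiply by $f$ and integrate to get
\begin{equation}\label{multiplier}
J=\lambda\Big(\int v_0^{p+1}+\frac{s_2}{p+1}\,t\,\Pi'(t)\Big).
\end{equation}
By (\ref{pi}) and the equality in (\ref{constraints}), the bracket lies between $\frac12$ and $1+\frac2\ell$. The same holds with the roles of $f$ and $g$ exchanged. Set
$$\kappa=\frac{1+2/\ell}J,\qquad u=\kappa\,\Gr f,\qquad v=\kappa\,\Gr g .$$
Then $1\le\kappa\lambda\le3$, and therefore
\begin{equation}\label{sandwich}
u_0\le u\le3\big(u_0+K^{-1}u_0^{s_1-q}\big),\qquad v_0\le v\le3\big(v_0+K^{-1}v_0^{s_2-p}\big).
\end{equation}

\medskip
\noindent{\bf Step 2}: With $h=4^{-1/\epsilon}$, we have
\begin{equation}\label{tail}
\int_{\{u\ge h\}}u^{s_1}\le e^{8\nu},\qquad\int_{\{v\ge h\}}v^{s_2}\le e^{8\nu}.
\end{equation}

By (\ref{eps}), $1/\epsilon\le n\nu$. Hence $6^3(6/h)^{5/n}\le e^{8\nu}<K$, provided $n^{1/25}\ge e^9$ and $\ell$ is large. Put $\sigma=q+1-s_1$, so that $0<\sigma\le5/n$. If $u_0<K^{-1/\sigma}$ at some point, then (\ref{sandwich}) gives $u\le6K^{-1/\sigma}\le6K^{-n/5}<h$ there. So on $\{u\ge h\}$ we have $u_0\ge K^{-1/\sigma}$, and (\ref{sandwich}) gives $u\le6u_0$. Consequently,
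$$\int_{\{u\ge h\}}u^{s_1}\le h^{-\sigma}\,6^{q+1}\int u_0^{q+1}\le e^{8\nu}.$$
The estimate for $v$ is obtained in the same way.

\medskip
\noindent{\bf Step 3}: The penalization is not active.

Let $I=\max\{\int u^{s_1},\int v^{s_2}\}$, which is finite by Lemma \ref{green}(ii). The two unknowns play symmetric roles, so we may assume $I=\int u^{s_1}$. Set $\mu=\min\{1,2K/I\}$. By (\ref{apriori}) and $v_0\le v$, we have $\int v_0^{s_2}\le\mu I$.

Let $r=s_1-\epsilon$ and $\phi=u^{r/2}$. By (\ref{conjugate}), $\frac p{s_2}+\frac{r-1}{s_1}=1$. Lemma \ref{green}(iii) and H\"older's inequality yield
$$\E(\phi)\le c_r\kappa\int v_0^pu^{r-1}\le c_r\kappa\,\mu^{p/s_2}I .$$
Here $c_r=1+\frac{(2-r)^2}{4(r-1)}\le1+C/n^2$. So (\ref{level}) gives $c_r\kappa\le n^{1+0.52/n}$.

The function $\omega=\mu^{1/s_1}u\,{\bf 1}_{\{u<h\}}$ satisfies the hypotheses of Lemma \ref{form} with $s=s_1$. Since $\frac p{s_2}-\frac\epsilon{s_1}=\frac1{s_1}$ and $\mu\le1$, we obtain
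$$\int_{\{u<h\}}u^{s_1}=\mu^{-\epsilon/s_1}\int\omega^\epsilon\phi^2\le n^{-1-0.54/n}\,n^{1+0.52/n}\,\mu^{1/s_1}I\le n^{-0.02/n}I .$$
Together with (\ref{tail}), this gives
$$I\le\frac{e^{8\nu}}{1-n^{-0.02/n}}\le\frac K\ell$$
for large $\ell$. As $u_0\le u$ and $v_0\le v$, the functions $\Pi$ and $\Pi'$ vanish in (\ref{constraints}), (\ref{el}) and (\ref{multiplier}), and in their counterparts for $\Gr f$. Both multipliers therefore equal $J$. Renaming $(u_0,v_0,J)$ as $(u_R,v_R,J_R)$, we have shown that
\begin{equation}\label{dirichlet}
J_Ru_R=\Gr(v_R^p),\qquad J_Rv_R=\Gr(u_R^q),\qquad\int u_R^{q+1}=\int v_R^{p+1}=1,
\end{equation}
and that (\ref{level}) and (\ref{apriori}) hold for these quantities.

\medskip
\noindent{\bf Step 4}: The limit $R\to\infty$.

The integers $n,\ell$ and the exponents are now fixed. Constants may depend on them, but not on $R$.

Suppose that $u_R$ and $v_R$ are bounded in $L^{\theta(q+1)}$ and $L^{\theta(p+1)}$ for some $\theta\ge1$. This is true for $\theta=1$. We have
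$$\frac p{\theta(p+1)}-\frac2D\le\frac1{\theta(q+1)}-\Big(\frac2D-\frac2Q\Big),$$
and similarly with $p$ and $q$ exchanged. So (\ref{level}), (\ref{dirichlet}) and Lemma \ref{green}(i) lower $1/\theta$ by a fixed amount. After finitely many iterations, $u_R$ and $v_R$ are bounded in $L^\infty$.

By (\ref{apriori}), they are then bounded in $L^2$. They belong to $H_R$, and $\E(u_R)+\E(v_R)\le C/J_R$. Interpolating with $\int u_R^{q+1}=1$, we also have $\|u_R\|_t\ge c(t)>0$ for every finite $t\ge2$. By Lemma \ref{sobolev}, $J_R$ is therefore bounded above. If $p=q$, subtract the two equations and test with $u_R-v_R$ to get $u_R=v_R$.

It remains to show that $u_R$ does not escape to infinity. Let $\mathcal U$ be the unit ball of $G$. Covering $G$ by left translates of $\mathcal U$ with bounded overlap and using the Folland-Stein inequality on each of them, as in Lions' lemma \cite{li}, one has
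$$\int_G|F|^{2+4/Q}\le C\sup_{\gamma\in G}\Big(\int_{\gamma\mathcal U}F^2\Big)^{2/Q}\int_G\left(|\nabla_GF|^2+F^2\right).$$
Apply this to $F=(u_R\circ\pi)\chi(w)$, with a fixed cut-off function $\chi$ and $u_R$ extended by zero. We find points $\gamma_R\in G$ such that $\int_{\gamma_R\mathcal U}(u_R\circ\pi)^2\ge c>0$. Write $\pi(\gamma_R)=(x_R,\Xi_R)$. By (\ref{law}), among the points of $\gamma_R\mathcal U$ with a given $z$, each $w_j$ ranges in an interval of length at most $C/(1+|x_R|)$. Hence
$$c\le C(1+|x_R|)^{-\ell}\int_{\pi(\gamma_R\mathcal U)}u_R^2 .$$
It follows that $x_R$ is bounded. By (\ref{law}) again, $\pi(\gamma_R\mathcal U)$ then lies in a Euclidean ball of fixed radius about $(x_R,\Xi_R)$, on which $\int u_R^2\ge c$. If $|\Xi_R|$ were unbounded, the action of $O(\ell)$ would produce arbitrarily many disjoint copies of this ball, against the $L^2$ bound. So $\int u_R^2\ge c$ on a fixed compact set.

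Along a subsequence, $J_R\to J_\infty\in(0,\infty)$ and $(u_R,v_R)\to(\bar u,\bar v)$ in $L^2_{loc}$, with $\bar u\not\equiv0$. The functions $\bar u\circ\pi$ and $\bar v\circ\pi$ are bounded and non-negative, and they solve (\ref{main}) in the sense of distributions, with the factor $1/J_\infty$ on the right-hand sides. A dilation of $G$ removes this factor. By subelliptic regularity \cite{fo} and the strong maximum principle \cite{bo}, both functions are positive and smooth. They coincide if $p=q$. Since $\bar u\circ\pi$ is constant on the fibers of $\pi$, its $(q+1)$-th power is not integrable on $G$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Corollaries \ref{scalar} and \ref{steps}:} If $p=q$, then (\ref{band}) reads $p=\frac{Q'+2}{Q'-2}$, and $u=v$ solves (\ref{single}). If $q=1$, it reads $p=\frac{Q'+4}{Q'-4}$, and $\Delta_G^2v=v^p$. This proves Corollary \ref{scalar}.

Let $G'$ be any Carnot group of step $r\ge3$. Take $\ell$ so large that the homogeneous dimension of $G_{n,\ell}\times G'$ is smaller than $Q_*$. The exponent $p=\frac{Q_*+2}{Q_*-2}$ is then subcritical for the product, and the solution $u$ of Corollary \ref{scalar} solves (\ref{single}) there. If $\delta_t$ denotes the dilations, the solutions $t^{2/(p-1)}u\circ\delta_t$ are unbounded at the origin as $t\to\infty$. \hfill$\Box$

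\medskip
\noindent{\bf Remark}: The groups obtained here have very large dimension, and we have not tried to optimize $n$ or $\delta$. The exact Liouville threshold on $G_{n,\ell}$ is not determined. Our construction says nothing about groups of step two. In particular, it leaves open Conjecture \ref{conj} for systems on the Heisenberg groups.

\end{document}
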